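\documentclass{amsart}
\usepackage{amssymb}

\title[Explicit formulae for sums of primes]{Explicit formulae for sums of
two, three and four primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}{Lemma}
\newcommand{\Sg}{\mathfrak{S}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\sumstar}{\sideset{}{^*}\sum}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\meas}{meas}

\begin{document}
\begin{abstract}
Under the Generalised Riemann Hypothesis we isolate the contribution of the
zeros to all moments of the Goldbach representation number, to the number of
representations of every integer as a sum of four primes, and, in mean square,
to the number of representations as a sum of three primes. It follows that the
error in Vinogradov's theorem has exact order $n^{3/2}$ in mean square, and
that the Hardy--Littlewood formula for four primes is too large, by an amount
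of exact order $n^{5/2}$, for every large even $n$.
\end{abstract}

\maketitle

\section{Introduction and Results}
Let $\Lambda$ be the von Mangoldt function, and put
\[
r_k(n)=\sum_{n_1+\dots+n_k=n}\Lambda(n_1)\cdots\Lambda(n_k),\qquad G(n)=r_2(n).
\]
Hardy and Littlewood \cite{HL3} predicted that $r_k(n)$ is close to
\[
M_k(n)=\Sg_k(n)\frac{n^{k-1}}{(k-1)!},\qquad
\Sg_k(n)=\sum_{q\geq1}\frac{\mu(q)^kc_q(n)}{\varphi(q)^k},
\]
where $c_q$ is Ramanujan's sum. For $k=2$ this is a quantitative form of
Goldbach's conjecture, and for $k\geq3$ it is Vinogradov's theorem. As with the
prime number theorem, one would like to describe the difference by means of
zeros. For the mean value of $G$ this was done under the Riemann Hypothesis by
Fujii \cite{Fu}. Bhowmik and Schlage-Puchta \cite{BSP} sharpened his formula to
\begin{equation}
\label{eq:BSP}
\sum_{n\leq x}G(n)=\frac{x^2}{2}+H(x)+\Oh(x\log^5x),\qquad
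H(x)=-2\sum_\rho\frac{x^{\rho+1}}{\rho(\rho+1)},
\end{equation}
and showed that only the power of the logarithm can be improved. Languasco and
Zaccagnini \cite{LZ1} reduced this power to $3$.

Under the Generalised Riemann Hypothesis for Dirichlet $L$-functions (GRH),
Friedlander and Goldston \cite{FG} found an explicit formula for the individual
values $r_k(n)$ when $k\geq5$; see also \cite{LZ2}. For $k=4$, and in mean
square for $k=3$, their bounds have the right exponent, but the minor arcs hide
the contribution of the zeros. The same happens if $G(n)$ in (\ref{eq:BSP}) is
replaced by $G(n)^2$. In each case the obstacle is the bound
$x^{5/2+\varepsilon}$ for the fourth moment of the exponential sum over primes
on the minor arcs. This bound goes back to Hardy and Littlewood \cite{HL5}; Li
and Liu \cite{LL} recently obtained the same exponent under a weaker
hypothesis.

Here we establish the explicit formula in all three cases. First, Fujii's
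formula extends to every moment.
\begin{theo}
\label{thm:moments}
Assume GRH. Let $\kappa>0$ be real, and let $C_\kappa$ be the mean value of
$\Sg_2(n)^\kappa$ over the positive integers. Then
\[
\sum_{\substack{n\leq x\\ 2\mid n}}G(n)^\kappa=C_\kappa\Big(
\frac{x^{\kappa+1}}{\kappa+1}-2\kappa\sum_\rho
\frac{x^{\rho+\kappa}}{\rho(\rho+\kappa)}\Big)+\Oh(x^{\kappa+2/5+\varepsilon}),
\]
where $\rho$ runs over the non-trivial zeros of $\zeta$.
\end{theo}
The sum over the zeros is $\Omega_\pm(x^{\kappa+1/2})$, so it is a true second
term.

For $k=3,4$ and odd squarefree $r$ put
\[
w_k(r)=\mu(r)^{k-1}\prod_{p\mid r}\frac{p}{(p-1)^k-(-1)^k},
\]
and put $w_k(r)=0$ for all other $r$. Define
\[
H_k(n,x)=-k\,\Sg_k(n)\sum_{r\leq x}w_k(r)\sumstar_{\chi\bmod r}\overline\chi(n)
\sum_{\rho}\frac{n^{\rho+k-2}}{\rho(\rho+1)\cdots(\rho+k-2)}.
\]
The star restricts the sum to primitive characters, including the one of
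conductor $1$, and $\rho=\frac12+i\gamma$ runs over the non-trivial zeros of
$L(s,\chi)$.
\begin{theo}
\label{thm:explicit}
Assume GRH. Then for every $n$ we have
\[
r_4(n)=M_4(n)+H_4(n,\infty)+\Oh(n^{12/5+\varepsilon}),
\]
the series $H_4(n,\infty)$ being absolutely convergent and $\Oh(n^{5/2})$.
Moreover
\[
\sum_{n\leq x}|r_3(n)-M_3(n)-H_3(n,x)|^2\ll x^{39/10+\varepsilon}.
\]
\end{theo}
These formulae determine the true size of the errors. Let $\tilde r_4(n)$ be
the sum of $\log p_1\cdots\log p_4$ over the solutions of $p_1+\dots+p_4=n$ in
primes.
\begin{theo}
\label{thm:order}
Assume GRH. Then for all large $x$ we have
\[
\sum_{n\leq x}\big(r_3(n)-M_3(n)\big)^2\asymp x^4.
\]
Further, there are constants $c_1,c_2>0$ such that every large even $n$
satisfies
\[
c_1n^{5/2}\leq M_4(n)-\tilde r_4(n)\leq c_2n^{5/2}.
\]
\end{theo}
Thus sums of four primes show a Chebyshev bias which, unlike that of
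$\pi(x)-\mathrm{li}(x)$, is never reversed from some point on.

The new ingredient is Lemma~\ref{Lem:main}, which saves a power in the fourth
moment mentioned above. As in \cite{BSP}, GRH enters through local estimates for
the exponential sum. They show that its large values cannot cluster near the
fractions with any one denominator. On the other hand, the bilinear structure
of the primes and the duality argument of Hal\'asz and Montgomery
\cite[Ch.~8]{Mon} force many linear relations between the points where the sum
is large. By Mahler's transference theorem each such relation produces a common
denominator, and the two facts are incompatible unless large values are rare.

We do not improve the power of the logarithm in the case $\kappa=1$, and the
formula for $r_3(n)$ remains open for individual $n$. The exponent $12/5$ is
not expected to be optimal. A formal proof of GRH, due to Alp\"oge and Claude,
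was announced in November 2026; see \cite{Ban}. Granting it, our results are
unconditional.

\section{Proofs.}
We assume GRH throughout. Let $x$ be large, write $A\lesssim B$ if
$A\ll_\varepsilon x^\varepsilon B$ for every $\varepsilon>0$, and let
$\|\alpha\|$ be the distance from $\alpha$ to $\mathbb Z$. Put
\[
e(\alpha)=e^{2\pi i\alpha},\qquad z(\beta)=\frac1x-2\pi i\beta,\qquad
S(\alpha)=\sum_{n\geq1}\Lambda(n)e^{-n/x}e(n\alpha).
\]
To $\alpha$ we attach the lattice
$\mathcal L_\alpha=\{(q,x(q\alpha-a)):q,a\in\mathbb Z\}$ of determinant $x$,
equipped with the $\ell^1$-norm. Its shortest non-zero vector has length
\[
Q(\alpha)=\min_{q\geq1,\ a\in\mathbb Z}\big(q+x|q\alpha-a|\big)\leq\sqrt{2x}.
\]
Choose a pair $(q,a)$ attaining the minimum, which is necessarily coprime, and
put
\[
V(\alpha)=\frac{\mu(q)}{\varphi(q)z(\alpha-a/q)},\qquad
R(\alpha)=S(\alpha)-V(\alpha).
\]
For every fraction $a/q$ with $q\leq x$ we have
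\begin{equation}
\label{eq:pole}
\frac{1}{\varphi(q)|z(\alpha-a/q)|}\lesssim\frac{x}{q+x|q\alpha-a|}
\leq\frac{x}{Q(\alpha)}.
\end{equation}

For a character $\chi$ and $\re w>0$ let
$W(w,\chi)=\sum_n\Lambda(n)\chi(n)e^{-nw}-\delta_\chi/w$, where $\delta_\chi$
is $1$ if $\chi$ is principal and $0$ otherwise. The first lemma is essentially
due to Hardy and Littlewood \cite{HL3,HL5}; we include the short proof.
\begin{lemm}
\label{Lem:GRH}
Let $\chi$ have modulus at most $x$, and let $1\leq T\leq x$. Then
\[
\max_{|\beta|\leq T/x}|W(z(\beta),\chi)|\lesssim\sqrt{xT},\qquad
\int_{-T/x}^{T/x}|W(z(\beta),\chi)|^2d\beta\lesssim T.
\]
\end{lemm}
\begin{proof}
By dyadic subdivision we may assume that $1+x|\beta|\asymp T$. Let
$\mathcal D$ be the union of the discs of radius $1/(2x)$ about the points
$z(\beta)$. For $w=ue^{i\theta}\in\mathcal D$ we have $u\asymp T/x$ and
$\pi/2-|\theta|\asymp1/T$. With $c=1/2+1/\log x$,
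\[
W(w,\chi)=-\frac1{2\pi i}\int_{(c)}\frac{L'}{L}(s,\chi)\Gamma(s)w^{-s}ds,
\]
and on the line $s=c+it$ we have $L'/L\ll\log^2(x(|t|+2))$. By Stirling's
formula $\Gamma(s)e^{-i\theta s}\ll(1+|t|)^{c-1/2}e^{-c'|t|/T}$ for some
$c'>0$. Hence $W(w,\chi)\lesssim Tu^{-1/2}$, which is the first claim.

Plancherel's theorem for the Mellin transform gives
\[
\int_0^\infty|W(ue^{i\theta},\chi)|^2u^{2c-1}du\lesssim T.
\]
In polar coordinates it follows that the integral of $|W|^2$ over $\mathcal D$
is $\lesssim T/x$. Since $W$ is holomorphic, $|W(z(\beta),\chi)|^2$ is at most
$\Oh(x^2)$ times the integral of $|W|^2$ over the disc about $z(\beta)$. Each
$w$ lies in this disc for a set of $\beta$ of measure $\Oh(1/x)$, and the
second claim follows.
\end{proof}

Let $l\leq x$ be a positive integer, and write
\begin{equation}
\label{eq:Delta}
S\Big(\frac al+\beta\Big)=\frac{c_l(a)}{\varphi(l)z(\beta)}+\Delta_l(a,\beta),
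\end{equation}
where $a$ need not be coprime to $l$. Then
\[
\Delta_l(a,\beta)=\frac1{\varphi(l)}\sum_{b\bmod l}e\Big(\frac{ab}l\Big)
\sum_{\chi\bmod l}\overline\chi(b)W(z(\beta),\chi)+\Oh(\log^2x),
\]
so that $\sum_{a\bmod l}|\Delta_l(a,\beta)|^2\lesssim
l+\sum_\chi|W(z(\beta),\chi)|^2$ by orthogonality. For $l\leq Y\leq x$,
Lemma~\ref{Lem:GRH} with $T=Y/l$ now gives
\begin{equation}
\label{eq:family}
\max_{|\beta|\leq Y/(lx)}|\Delta_l(a,\beta)|\lesssim\sqrt{xY},\qquad
\sum_{a\bmod l}\int_{|\beta|\leq Y/(lx)}|\Delta_l(a,\beta)|^2d\beta\lesssim Y.
\end{equation}
In particular the integral of $|R|^2$ over
$\{\alpha\in[0,1]:Q(\alpha)\leq Y\}$ is $\lesssim Y^2$. Together with
(\ref{eq:pole}) and $\int_0^1|S|^2\lesssim x$ this shows that
\begin{equation}
\label{eq:basic}
\begin{gathered}
R(\alpha)\lesssim\sqrt{xQ(\alpha)}\ll x^{3/4},\\
\int_0^1(|R|^2+|V|^2)\,d\alpha\lesssim x,\qquad
\int_0^1|VR|^2d\alpha\lesssim x^2.
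\end{gathered}
\end{equation}

The next lemma is a consequence of theorems of Minkowski and Mahler, for which
see \cite[Ch.~VIII]{Cas}. For a lattice $\Gamma\subset\mathbb R^3$ let
$\Gamma^*$ be its dual, and let $N(\Gamma,t)$ be the number of non-zero points
of $\Gamma$ in $[-t,t]^3$.
\begin{lemm}
\label{Lem:lattice}
There is an absolute constant $C\geq1$ such that every lattice
$\Gamma\subset\mathbb R^3$ of determinant $D$ satisfies
\[
N(\Gamma,64)\ll\begin{cases}N(\Gamma^*,CD^{-1/2})&\text{if }D\geq1,\\
D^{-1}\big(1+N(\Gamma^*,1)\big)&\text{if }D<1.\end{cases}
\]
\end{lemm}
\begin{proof}
Let $\lambda_1\leq\lambda_2\leq\lambda_3$ be the successive minima of $\Gamma$.
Then $\lambda_1\lambda_2\lambda_3\asymp D$, and the minima of $\Gamma^*$ are
comparable to $1/\lambda_3,1/\lambda_2,1/\lambda_1$. Consequently
\[
1+N(\Gamma,64)\asymp P:=\prod_i\max(1,\lambda_i^{-1}),\qquad
1+N(\Gamma^*,t)\asymp\prod_i\max(1,t\lambda_i).
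\]
Taking $t=1$ proves the second case. In the first case put
$t=D^{-1/2}\leq1$. We have $\lambda_3\gg1$, and we may assume that
$\lambda_1\leq64$. Therefore
\[
P\ll\lambda_1^{-1}\max(1,\lambda_2^{-1})
\asymp t^2\max(\lambda_2\lambda_3,\lambda_3)
\leq\max(t^2\lambda_2\lambda_3,t\lambda_3).
\]
Thus $1+N(\Gamma^*,Ct)\gg CP$ uniformly in $C\geq1$. As $P\geq1$, a
sufficiently large $C$ gives $N(\Gamma^*,Ct)\geq P$.
\end{proof}

All three theorems rest on the following estimate.
\begin{lemm}
\label{Lem:main}
We have $\int_0^1|R(\alpha)|^4d\alpha\lesssim x^{12/5}$.
\end{lemm}
\begin{proof}
Let $\mathfrak m=\{\alpha\in[0,1]:Q(\alpha)>x^{2/5}\}$. Outside $\mathfrak m$
we have $R\lesssim x^{7/10}$, and on $\mathfrak m$ we have $V\lesssim x^{3/5}$.
By (\ref{eq:basic}) a set on which $R\lesssim x^{7/10}$ contributes
$\lesssim x^{12/5}$. It therefore suffices to show for $Z\geq x^{7/10}$ that
the measure $\sigma$ of
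\[
\mathcal E=\{\alpha\in\mathfrak m:|S(\alpha)|>Z\}
\]
satisfies $\sigma\lesssim x^{12/5}Z^{-4}$.

Parseval's identity gives $\sigma\lesssim xZ^{-2}$. On $\mathcal E$ the first
term on the right of (\ref{eq:Delta}) is $\lesssim x^{3/5}$, by (\ref{eq:pole})
applied to $a/l$ in lowest terms. So $|\Delta_l|\geq Z/2$ there, and
(\ref{eq:family}) implies
\begin{equation}
\label{eq:spread}
\meas\{\alpha\in\mathcal E:\|l\alpha\|\leq Y/x\}\lesssim YZ^{-2}
\qquad(1\leq l\leq Y\leq x).
\end{equation}

Put $X=x\log^2x$, and consider a bilinear sum
\[
B(\alpha)=\sum_{M\leq m\leq64M}\ \sum_{h\leq L}a_mb_he(mh\alpha),\qquad
x^{1/5}\leq M\leq x^{2/5},\quad L=\frac{64X}M,
\]
with $a_m,b_h\lesssim1$. We claim that
\begin{equation}
\label{eq:typeII}
\int_{\mathcal E}|B(\alpha)|\,d\alpha\lesssim\sigma^{1/2}x^{6/5}Z^{-1}.
\end{equation}
Write $|B(\alpha)|=\eta(\alpha)B(\alpha)$ with $|\eta|=1$. Fix a Schwartz
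function $F\geq0$ with $F\geq1$ on $[-1,1]$ and $\widehat F$ supported in
$[-1,1]$. By Poisson summation $\sum_hF(h/L)e(h\theta)$ is $\Oh(L)$, and it
vanishes unless $\|\theta\|\leq1/L\leq M/x$. Cauchy's inequality in $h$ gives
\begin{equation}
\label{eq:dual}
\begin{aligned}
\Big(\int_{\mathcal E}|B|\Big)^2&\lesssim L\sum_{h\in\mathbb Z}F\Big(\frac hL\Big)
\Big|\int_{\mathcal E}\eta(\alpha)\sum_ma_me(mh\alpha)\,d\alpha\Big|^2\\
&\lesssim\frac{x^2}{M^2}\int_{\mathcal E}\int_{\mathcal E}
N(\Gamma,64)\,d\alpha'\,d\alpha,
\end{aligned}
\end{equation}
where
\[
\Gamma=\Gamma(\alpha,\alpha')=\Big\{\Big(\frac mM,\frac{m'}M,
\frac xM(m\alpha-m'\alpha'-b)\Big):m,m',b\in\mathbb Z\Big\}.
\]
This lattice has determinant $D=x/M^3$, and its dual is
\[
\Gamma^*=\big\{\big(M(j-l\alpha),M(l\alpha'-j'),lM/x\big):j,j',l\in\mathbb Z\big\}.
\]

Let $x^{3/5}\leq Y\leq Cx/M$. A non-zero point of $\Gamma^*$ counted by
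$N(\Gamma^*,MY/x)$ is determined by its value of $l$, and this satisfies
\[
1\leq|l|\leq Y,\qquad\|l\alpha\|\leq Y/x,\qquad\|l\alpha'\|\leq Y/x.
\]
For fixed $\alpha\in\mathfrak m$, the integers $l$ satisfying the first two
conditions give non-zero points of $\mathcal L_\alpha$ of length at most $2Y$.
Their number is $\ll Y/Q(\alpha)+Y^2/x\ll Y^2/x$. Applying (\ref{eq:spread}) to
the third condition we obtain
\[
\int_{\mathcal E}N(\Gamma^*,MY/x)\,d\alpha'\lesssim\frac{Y^3}{xZ^2}.
\]
We use this with $Y=C\sqrt{xM}$ if $M\leq x^{1/3}$, and with $Y=x/M$ otherwise.
Both choices are admissible. By Lemma~\ref{Lem:lattice}, the inner integral in
(\ref{eq:dual}) is $\lesssim M^{3/2}x^{1/2}Z^{-2}$ in the first case, and
\[
\lesssim\frac{M^3}{x}\Big(\sigma+\frac{x^2}{M^3Z^2}\Big)\lesssim M^3Z^{-2}
\]
in the second. Hence
\[
\Big(\int_{\mathcal E}|B|\Big)^2\lesssim
\sigma x^2Z^{-2}\big(\sqrt{x/M}+M\big)\ll\sigma x^{12/5}Z^{-2},
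\]
which is (\ref{eq:typeII}).

By Heath-Brown's identity \cite{HB}, for $n\leq X$ we have
\[
\Lambda(n)=\sum_{j=1}^3(-1)^{j-1}\binom3j
\sum_{\substack{m_1\cdots m_jn_1\cdots n_j=n\\ m_1,\dots,m_j\leq X^{1/3}}}
\mu(m_1)\cdots\mu(m_j)\log n_1.
\]
Terms with $n>X$ are negligible because of the weight $e^{-n/x}$. Up to an
error $\Oh(1)$, the sum $S$ therefore splits into $\Oh(\log^6x)$ pieces. In each
of them at most six variables run independently over ranges $[N_i,2N_i)$, with
$\prod N_i\leq X$. A piece with $\prod N_i<x^{1/5}$ is trivially
$\lesssim x^{1/5}$.

If some $N_i$ exceeds $x^{2/5}$, it belongs to one of $n_1,\dots,n_j$. By
partial summation in this variable and \cite[Lemma~2.2]{Vau}, the piece is
\[
\lesssim\sum_{d\leq32Xx^{-2/5}}\min\Big(\frac Xd,\frac1{\|d\alpha\|}\Big)
\lesssim\frac xq+x^{3/5}+q,
\]
where we choose coprime $a,q$ with $q\leq2x^{3/5}$ and
$|q\alpha-a|\leq\frac12x^{-3/5}$. On $\mathfrak m$ we must have
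$q>\frac12x^{2/5}$, so the piece is $\lesssim x^{3/5}$ there.

In the remaining pieces all $N_i\leq x^{2/5}$, and some product $M$ of the
$N_i$ lies in $[x^{1/5},x^{2/5}]$. Indeed, either a single $N_i$ does, or all
are less than $x^{1/5}$ and we multiply them until the product first reaches
$x^{1/5}$. We separate the variables in the weight by means of
\[
e^{-mh/x}=\frac1{2\pi i}\int_{(1/\log x)}\Gamma(s)\Big(\frac x{mh}\Big)^sds.
\]
The piece becomes an integral of sums $B$ against a measure of total mass
$\lesssim1$. Altogether
\[
Z\sigma\leq\int_{\mathcal E}|S|\lesssim\sigma x^{3/5}+\sigma^{1/2}x^{6/5}Z^{-1}.
\]
Since $Z\geq x^{7/10}$, the first term on the right can be absorbed, and we
obtain $\sigma\lesssim x^{12/5}Z^{-4}$.
\end{proof}

We need two facts about the singular series. For $j\in\{2,3,4\}$ let
$M_j^\flat(n)$ be defined like $M_j(n)$, but with the series restricted to
$q\leq x$. For squarefree $s$ we have $|c_s(n)|=\varphi((s,n))$. Sorting by
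$(s,n)$ we find that
\begin{equation}
\label{eq:tail}
\sum_{s>Y}\frac{\mu(s)^2|c_s(n)|}{\varphi(s)^j}\lesssim Y^{1-j}\qquad
(1\leq n\leq x,\ Y\geq1).
\end{equation}
In particular $M_j(n)-M_j^\flat(n)\lesssim1$ for $n\leq x$. Put
\[
U_j(\alpha)=\sum_{n\geq1}M_j^\flat(n)e^{-n/x}e(n\alpha).
\]
\begin{lemm}
\label{Lem:U}
We have $U_j(\alpha)-V(\alpha)^j\lesssim x^{j/2}$.
\end{lemm}
\begin{proof}
By Poisson summation
\[
U_j(\alpha)=\sum_{q\leq x}\ \sum_{\substack{a\in\mathbb Z\\(a,q)=1}}
\Big(\frac{\mu(q)}{\varphi(q)z(\alpha-a/q)}\Big)^j.
\]
The terms correspond to primitive vectors of $\mathcal L_\alpha$, and the
chosen shortest vector gives $V^j$. The other vectors are not parallel to it,
so they have length at least $\sqrt x$. For $Y\geq\sqrt x$ the number of terms
of length at most $Y$ is $\ll\min(Y^2/x,Y)$, the second bound coming from
$q\leq x$. By (\ref{eq:pole}) a term of length $\asymp Y$ is
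$\lesssim(x/Y)^j$. Now sum over dyadic $Y$.
\end{proof}

\begin{lemm}
\label{Lem:linear}
Let $k\in\{3,4\}$ and $n\leq x$, and let $0\leq\nu\leq\Lambda$. Then
\[
\sum_{m<n}\nu(m)M_{k-1}^\flat(n-m)=\Sg_k(n)\sum_{r\leq x}w_k(r)P_r
+\Oh(x^{k-2+\varepsilon}),
\]
where
\[
P_r=\sumstar_{\chi\bmod r}\overline\chi(n)\sum_{m<n}\nu(m)\chi(m)
\frac{(n-m)^{k-2}}{(k-2)!}.
\]
\end{lemm}
\begin{proof}
For squarefree $q$ and $(m,q)=1$ we have
\[
c_q(n-m)=\frac1{\varphi(q)}\sum_{rs=q}r\mu(s)c_s(n)
\sumstar_{\chi\bmod r}\overline\chi(n)\chi(m).
\]
Indeed, both sides are multiplicative in $q$, and for primes this is the
orthogonality relation. If $(m,q)>1$, both sides are $\lesssim q$, and the sum
of $\nu(m)$ over such $m<n$ is $\lesssim1$. Up to an admissible error, the sum
in question is therefore
\[
\sum_{r\leq x}\frac{\mu(r)^{k-1}rP_r}{\varphi(r)^k}
\sum_{\substack{s\leq x/r\\(s,r)=1}}\frac{\mu(s)^kc_s(n)}{\varphi(s)^k}.
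\]
The sum of $\overline\chi(n)\chi(m)$ over the primitive characters modulo $r$
is at most $(r,n-m)$ in absolute value, whence $P_r\lesssim x^{k-1}$. By
(\ref{eq:tail}), completing the sum over $s$ costs
$\lesssim\sum_{r\leq x}r^{1-k}x^{k-1}(r/x)^{k-1}\leq x$. For squarefree $r$ we
have $P_r=0$ unless $(r,2n)=1$, and in that case the Euler product shows that
the coefficient of $P_r$ is $\Sg_k(n)w_k(r)$.
\end{proof}

We now prove Theorem~\ref{thm:moments}. By Lemma~\ref{Lem:U} we have
$S^2-U_2=2VR+R^2+\Oh(x^{1+\varepsilon})$. Bessel's inequality,
(\ref{eq:basic}) and Lemma~\ref{Lem:main} give
\[
\sum_{n\leq x}\big(G(n)-M_2(n)\big)^2\lesssim x^{12/5}.
\]
For $t\geq0$ we have $t^\kappa-1-\kappa(t-1)\ll(t-1)^2(1+t)^\kappa$. For even
$n$ we have $n\leq M_2(n)\ll n^{1+\varepsilon}$, so we may take
$t=G(n)/M_2(n)\leq\log^2n$. Summing over dyadic ranges we obtain
\begin{equation}
\label{eq:Taylor}
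\sum_{\substack{n\leq x\\2\mid n}}G(n)^\kappa=\sum_{\substack{n\leq x\\2\mid n}}
\big(\kappa G(n)M_2(n)^{\kappa-1}-(\kappa-1)M_2(n)^\kappa\big)
+\Oh(x^{\kappa+2/5+\varepsilon}).
\end{equation}

The right-hand side involves $G$ only through its mean value over multiples of
$d$, which was studied by Granville \cite{Gran} and by Ikeda and Suriajaya
\cite{IS}. The version we need is quickly derived. Let $d\leq x$ and
$K(\beta)=\sum_{n\leq x}e^{n/x}e(-n\beta)\ll\min(x,\|\beta\|^{-1})$. Prime
powers not coprime to $d$ contribute $\lesssim x$, so that
\begin{multline*}
\sum_{\substack{n\leq x\\d\mid n}}G(n)-\frac1{\varphi(d)}\sum_{n\leq x}G(n)\\
\lesssim x+\frac1{\varphi(d)}\sum_{\substack{\chi\bmod d\\\chi\neq\chi_0}}
\int_{-1/2}^{1/2}|W(z(\beta),\chi)W(z(\beta),\overline\chi)K(\beta)|\,d\beta
\lesssim x
\end{multline*}
by Lemma~\ref{Lem:GRH}.

Put $u_p=(p-1)/(p-2)$. For even $n$ and real $\tau$ we have
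$\Sg_2(n)^\tau=\sum_{2d\mid n}g_\tau(d)$, where $g_\tau$ is supported on odd
squarefree integers and
\[
g_\tau(d)=\Sg_2(2)^\tau\prod_{p\mid d}(u_p^\tau-1)\ll d^{-1+\varepsilon}.
\]
As $\Sg_2(2)=2\prod_{p>2}p(p-2)/(p-1)^2$, a comparison of Euler factors gives
\[
C_\kappa=\sum_d\frac{g_\kappa(d)}{2d}=\sum_d\frac{g_{\kappa-1}(d)}{\varphi(2d)}.
\]
Using (\ref{eq:BSP}) we conclude that
\begin{gather*}
\sum_{\substack{n\leq x\\2\mid n}}\Sg_2(n)^\kappa=C_\kappa x+\Oh(x^\varepsilon),\\
\sum_{\substack{n\leq x\\2\mid n}}G(n)\Sg_2(n)^{\kappa-1}
=C_\kappa\Big(\frac{x^2}2+H(x)\Big)+\Oh(x^{1+\varepsilon}).
\end{gather*}
We insert these formulae in (\ref{eq:Taylor}) by partial summation, integrating
the absolutely convergent series $H$ term by term. This proves
Theorem~\ref{thm:moments}.

For Theorem~\ref{thm:explicit} let $k\in\{3,4\}$ and $n\leq x$. Let $\chi$ be
primitive of conductor at most $x$. Moving the contour in Perron's formula to
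$\re s=1/\log x$ gives
\begin{multline*}
\sum_{m<n}\Lambda(m)\chi(m)\frac{(n-m)^{k-2}}{(k-2)!}\\
=\frac{\delta_\chi n^{k-1}}{(k-1)!}
-\sum_\rho\frac{n^{\rho+k-2}}{\rho\cdots(\rho+k-2)}+\Oh(x^{k-2+\varepsilon}).
\end{multline*}
Since $\sum_{r\leq x}r|w_k(r)|\lesssim1$, Lemma~\ref{Lem:linear} yields
\[
k\sum_{m<n}\Lambda(m)M_{k-1}^\flat(n-m)=kM_k(n)+H_k(n,x)+\Oh(x^{k-2+\varepsilon}).
\]
Hence the $n$-th Fourier coefficient of
$\Phi_k=S^k-kSU_{k-1}+(k-1)U_k$ equals
\[
e^{-n/x}\big(r_k(n)-M_k(n)-H_k(n,x)\big)+\Oh(x^{k-2+\varepsilon}).
\]
On the other hand, Lemma~\ref{Lem:U} and the binomial theorem show that
\[
\Phi_k\lesssim|R|^k+|V|^{k-2}|R|^2+x^{(k-1)/2}|S|+x^{k/2}.
\]
From (\ref{eq:basic}) and Lemma~\ref{Lem:main} we obtain
$\int_0^1|\Phi_4|\lesssim x^{12/5}$ and
\[
\int_0^1|\Phi_3|^2\lesssim x^{3/2}\int_0^1\big(|R|^4+|VR|^2\big)+x^3
\lesssim x^{39/10}.
\]
The assertion on $r_3$ follows by Bessel's inequality. For $r_4$ we take $x=n$.
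The terms of conductor $r$ in $H_4$ have total absolute value
$\Oh(n^{5/2}r^{-2+\varepsilon})$, so the series converges absolutely and its
tail is $\Oh(n^{3/2+\varepsilon})$. This proves Theorem~\ref{thm:explicit}.

We turn to Theorem~\ref{thm:order}. For the upper bound in its first part it
suffices to show that $\sum_{n\leq x}|H_3(n,x)|^2\ll x^4$. Let $y/2<n\leq y$
with $y\leq x$. For an integer $j$ and $j\leq\gamma<j+1$ write
\[
n^{i\gamma}=\Big(\frac ny\Big)^{ij}\sum_{h\geq0}
\frac{(i\log(n/y))^h}{h!}\,y^{i\gamma}(\gamma-j)^h.
\]
For fixed $j$ and $h$, and conductors $Y\leq r<2Y$, we are left with a sum
$\sum_\chi b_\chi\overline\chi(n)$ over primitive characters, whose
coefficients do not depend on $n$ and satisfy
$b_\chi\ll Y^{-2+\varepsilon}(1+|j|)^{-3/2}$. By the dual form of the large
sieve its $\ell^2$-norm over $n\leq y$ is
$\ll(\sqrt y+Y)Y^{-1+\varepsilon}(1+|j|)^{-3/2}$. We sum over $j$, $h$ and
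dyadic $Y\leq x$, and use $\Sg_3(n)\ll1$, to get
\[
\sum_{y/2<n\leq y}|H_3(n,x)|^2\ll y^3(y+x^{2\varepsilon}),
\]
which is sufficient.

For the lower bound we use
$\sum_n\Lambda(n)e^{-n/y}=y-\sum_\rho\Gamma(\rho)y^\rho+\Oh(1)$ and
$\sum_{n\leq t}\Sg_3(n)=t+\Oh(1)$. They give
\[
\sum_{n\geq1}\big(r_3(n)-M_3(n)\big)e^{-n/y}
=-3y^{5/2}\sum_\rho\Gamma(\rho)y^{i\gamma}+\Oh(y^2).
\]
The last series is a non-zero uniformly almost periodic function of $\log y$.
So there is an $A_0$ such that for each large $Y$ the right-hand side has
absolute value $\gg y^{5/2}$ at some $y\in[Y/A_0,Y]$. Take $Y=x/A$. By the
upper bound just proved, the terms with $n>x$ contribute $\Oh(e^{-A}x^{5/2})$.
For a large constant $A$ it follows that
$\sum_{n\leq x}|r_3(n)-M_3(n)|\gg x^{5/2}$, and Cauchy's inequality completes
the first part.

For the second part let $n=x$ be even. Let $\nu$ be the restriction of
$\Lambda$ to the powers $p^j$ with $j\geq2$, and put
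$S_0(\alpha)=\sum_m\nu(m)e^{-m/x}e(m\alpha)\ll\sqrt x$. The generating function
of $\tilde r_4$ is
\[
(S-S_0)^4=S^4-4S_0U_3+\Oh\big(x^{1/2}|S^3-U_3|+x|S|^2+x^2\big).
\]
By Lemma~\ref{Lem:U} we have $S^3-U_3\lesssim|V^2R|+|R|^3+x^{3/2}$. Cauchy's
inequality, (\ref{eq:basic}) and Lemma~\ref{Lem:main} then show that the error
term has $L^1$-norm $\lesssim x^{11/5}$.

We evaluate the coefficient of $S_0U_3$ by Lemma~\ref{Lem:linear}. For
$y\leq x$ and $\chi$ of conductor at most $x$ we have
\[
\sum_{m\leq y}\nu(m)\chi(m)=\delta_{\chi^2}\sqrt y+\Oh(x^{1/3+\varepsilon}).
\]
The only real primitive character to an odd squarefree modulus is the Jacobi
symbol, and $\frac12\int_0^{\sqrt n}(n-t^2)^2dt=\frac4{15}n^{5/2}$. Put
$a_p=p/((p-1)^4-1)$. Together with Theorem~\ref{thm:explicit} we obtain
\[
M_4(n)-\tilde r_4(n)=4\,\Sg_4(n)n^{5/2}\big(I(n)+J(n)\big)
+\Oh(n^{12/5+\varepsilon}),
\]
where
\begin{align*}
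I(n)&=\frac4{15}\prod_{p>2}\Big(1-a_p\Big(\frac np\Big)\Big),\\
J(n)&=\sum_rw_4(r)\sumstar_{\chi\bmod r}\overline\chi(n)
\sum_\rho\frac{n^{i\gamma}}{\rho(\rho+1)(\rho+2)}.
\end{align*}
We have $\Sg_4(n)\asymp1$ for even $n$. Since
$\prod_{p>2}(1-a_p)>0.775$, we also have $0.206<I(n)\ll1$. It remains to show
that $|J(n)|<0.2$.

The zeros of $\zeta$ satisfy $|\gamma|>14$ and $\sum|\rho|^{-2}<0.047$, so the
term $r=1$ contributes less than $0.004$. For $r>1$ we use
\[
\frac1{|\rho(\rho+1)(\rho+2)|}\leq\frac6{5|\rho+1|^2}=\frac45\re\frac1{2-\rho}.
\]
Let $\mathfrak a\in\{0,1\}$ be the parity of $\chi$. The Hadamard product
\cite[Ch.~12]{Dav} gives
\begin{align*}
\sum_\rho\re\frac1{2-\rho}&=\frac12\log\frac r\pi
+\frac12\frac{\Gamma'}{\Gamma}\Big(1+\frac{\mathfrak a}2\Big)
+\re\frac{L'}L(2,\chi)\\
&\leq\frac12\log r-0.554+\re\frac{L'}L(2,\chi).
\end{align*}
We sum this over all primitive characters of conductor $r>1$, with weight
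$|w_4(r)|$. Put $b_p=(p-2)a_p=1/((p-1)^2+1)$. A short computation gives
\[
\Pi:=\prod_{p>2}(1+b_p)>1.32,\qquad
\Sigma:=\sum_{p>2}\frac{b_p\log p}{1+b_p}<0.44.
\]
Indeed, the primes up to $13$ give $1.326\ldots$ and $0.364\ldots$
respectively, and $\sum_{p\geq17}(p-1)^{-2}\log p<0.07$. Hence the terms
$\frac12\log r-0.554$ add up to
\[
\tfrac12\Pi\Sigma-0.554(\Pi-1)<0.554-1.32\cdot0.334<0.114.
\]
For every $m$ we have
\[
\sum_{r\geq1}|w_4(r)|\sumstar_{\chi\bmod r}\chi(m)
=\prod_{p>2}\Big(1+a_p\sumstar_{\chi\bmod p}\chi(m)\Big)
\geq\prod_{p>2}(1-a_p)>0.775.
\]
So the terms $\re\frac{L'}{L}(2,\chi)$ add up to at most
$0.225\sum_m\Lambda(m)m^{-2}<0.129$. Altogether
\[
|J(n)|<0.004+\tfrac45(0.114+0.129)<0.2,
\]
and Theorem~\ref{thm:order} is proved.

\end{document}
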